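\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=23mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title{Dulac's finiteness theorem for three-dimensional\\
competitive systems with elementary equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Three-dimensional competitive systems obey a Poincar\'e--Bendixson theorem, so
it is natural to ask whether analytic ones have finitely many limit cycles. We
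prove that they do, in every compact set containing no equilibrium with a
multiple zero eigenvalue. The theorem applies to all analytic irreducible
competitive or cooperative systems and to all analytic strictly competitive
Kolmogorov systems. Neutral heteroclinic cycles, resonances, and saddle-nodes
of any multiplicity are allowed. The invariant surface carrying the cycles is
in general not analytic, so planar finiteness theorems do not apply. We
construct a class of non-oscillating functions that is closed under passages
near three-dimensional equilibria, and use monotonicity to fit a curve of this
class through any accumulating sequence of cycles. No planar finiteness
theorem is assumed; the \'Ecalle--Ilyashenko theorem for elementary polycycles
in the plane is a special case. We do not obtain a bound uniform in parameters.
\end{abstract}

\section{Introduction and main results}
Let
\begin{equation}\label{eq:sys}
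 \dot x=F(x),\qquad x\in U\subset\R^3,
\end{equation}
be a real-analytic competitive system, with flow $\varphi_t$, of one of the two
standard types.
\begin{enumerate}
\item[(I)] $U$ is open and convex, $\partial_jF_i\le0$ for $i\ne j$, and
$DF(x)$ is irreducible for every $x\in U$.
\item[(K)] $U=\R^3_{\ge0}$ and $F_i=x_iG_i(x)$, where $G$ is analytic near $U$
and $\partial_jG_i<0$ on $U$ for all $i,j$.
\end{enumerate}
Type (I) covers irreducible cooperative systems after time reversal. Type (K)
is the general model of three competing species, and affine $G$ gives the
Lotka--Volterra equations. Hirsch \cite{H82,H88} showed that limit sets of such
systems lie on Lipschitz surfaces, so that their recurrent dynamics is planar
in the topological sense; see also \cite{Smith}. A \emph{limit cycle} is a
periodic orbit with a neighborhood containing no other periodic orbit.

Most work on the number of limit cycles has concerned lower bounds for
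Lotka--Volterra systems. The count rose from two \cite{HS} to four
\cite{GY,YHX}, and recently to nine in the papers of Wang, Shao and Dai
\cite{WSD} and Li, Tian and Yu \cite{LTY}. In the other direction, Zhu and
Smith \cite{ZS} proved finiteness for a class of analytic competitive systems
with a single hyperbolic equilibrium, and Xiao and Li \cite{XL} proved it for
Lotka--Volterra systems without heteroclinic polycycles. Corral,
Mart\'in-Vega and Sanz \cite{CMS} treated accumulation at an isolated Hopf
singularity in $\R^3$. None of these results addresses accumulation on a
polycycle. In the plane that is the core of Dulac's problem \cite{Dulac}, the
subject of the monographs of \'Ecalle \cite{Ecalle} and Ilyashenko \cite{Il}
(see \cite{Yeung} for a difficulty in the latter). A recent manuscript
\cite{OAI} gives a uniform bound for planar polynomial fields.

Call an equilibrium \emph{elementary} if zero is at most a simple eigenvalue of
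$DF$ there.

\begin{theorem}[Finiteness of limit cycles]\label{thm:main}
Let \eqref{eq:sys} be of type \textup{(I)} or \textup{(K)}, and let
$K\subset U$ be a compact set in which every equilibrium is elementary. Then
$K$ contains only finitely many limit cycles.
\end{theorem}

Nothing is assumed about connecting orbits, eigenvalue ratios or nonlinear
terms, and the equilibria need not be isolated. For population models it is
enough to inspect the points where all three nullclines meet.

\begin{corollary}[Three competing species]\label{cor:kol}
Let \eqref{eq:sys} be of type \textup{(K)}, and let each $G_i$ have a zero on
the positive $x_i$-axis. Suppose that every zero of $G$ in $U$ lies in
$\R^3_{>0}$ and has $\det DG\ne0$. Then the system has finitely many limit
cycles in the whole orthant.
\end{corollary}

\section{Nested asymptotics, local passages, and the return map}

Near a polycycle, the surface carrying the cycles contains terms such as $x^\mu$
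and $e^{-1/x}$ that come from the third direction, so there is no analytic
reduction to the plane. Saddle-nodes also produce towers of exponentials with
divergent coefficients, and oscillation could be hidden beyond all orders of
any one expansion. The proof has three steps. Section~\ref{sec:tame} constructs
a class of functions that cannot oscillate. Section~\ref{sec:pass} shows that
the class is closed under local passages. Section~\ref{sec:return} uses
monotonicity to solve the two-dimensional fixed-point equation inside the class.

The idea behind the first step is taken from \cite{OAI} and goes back to the
cochains of \cite{Il}: expand near the two edges of nested complex domains, and
return to the real axis by Cauchy corrections and the maximum principle. The
inductive definition of the class follows the pattern of \cite{GKS}. Here each
coefficient is defined on the whole of the next domain, which permits a short
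direct proof. No result of these works is used.

\subsection{A class of non-oscillating functions}\label{sec:tame}

The variable $\xi$, with $\eta=\Im\xi$, ranges over
$D_0=\{\Re\xi\ge r,\ |\eta|\le2\}$, and $r$ may be increased at any time.
Asymptotic relations are uniform as $\Re\xi\to\infty$. We write $f\ll g$ for
$f=o(g)$, and $c,C,\delta$ for positive constants. Functions on closed sets are
continuous, and are $C^1$ or holomorphic in the interior. A function is
\emph{real} if $f(\bar\xi)=\overline{f(\xi)}$. We fix a real sequence
$\xi_\nu\to\infty$ of \emph{sample points}.

\paragraph{Scales.}
Put $z_0=\xi$. Given $z_0,\dots,z_j$ and $D_0\supset\dots\supset D_j$, a
\emph{form} on $D_j$ is a function
\[
 \ell=b+\sum_{i=0}^jc_iz_i+\sum_{i=1}^jh_i,\qquad b,c_i\in\R,
\]
where $h_i$ is real, holomorphic and $O(|z_i|^{-2})$ on $D_i$. It is
\emph{positive of index $l$} if $c_l>0$ and $c_i=0$ for $i>l$. We consider
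sequences $z_j=e^{L_j}$, $1\le j\le n$, in which $L_1=\xi$ and $L_{j+1}-L_j$ is
a positive form on $D_j$. With $\epsilon_j=\pi/2-|\Im L_j|$, the domains and
their two \emph{bands} are
\[
 D_j=\{\xi\in D_{j-1}:\epsilon_j\ge|\eta|/|\xi|^2\},\qquad
 B_j^\pm=\{\xi\in D_j:\pm\eta>0,\ \epsilon_j\le|\arg\xi|\}.
\]
Write $s_j=\Re z_j$. Then $s_j\asymp\epsilon_j|z_j|$ on $D_j$, so on the bands
$e^{-c|z_j|}=O(e^{-Ns_j})$ for every $N$.

\begin{lemma}\label{lem:geo}
The following hold on $D_j$, $j\ge1$.
\begin{enumerate}
\item[\textup{(a)}] $|z_j|\gg|z_{j-1}|$, $s_j\gg s_{j-1}$,
$s_j\gtrsim|z_j|/\log^5|z_j|$, and
$0<\Im z_{j-1}/\eta\ll\Im z_j/\eta\le|z_j|^2$ for $\eta\ne0$.
\item[\textup{(b)}] If $|\eta|\le1/|z_j|$, the disc of radius $2/|z_j|$ about
$\xi$ lies in $D_j$, and $L_j$ varies by $o(1)$ on it.
\item[\textup{(c)}] A positive form of index $l$ satisfies $\ell\sim c_lz_l$,
$\Re\ell\sim c_ls_l$ and $\Im\ell\sim c_l\Im z_l$.
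\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $j$. Parts (a) and (b) are immediate for $z_1=e^\xi$. For
$j\ge2$ apply (c) on $D_{j-1}$ to $L_j$ and to $\ell=L_j-L_{j-1}$, of indices
$l$ and $l'$. From $\ell$ we get $|z_j|\gg|z_{j-1}|$ and
$\Im L_j/\eta>\Im L_{j-1}/\eta>0$, hence the comparison of imaginary parts.
From $L_j$ we get
\[
 |\xi|\lesssim s_l\asymp\log|z_j|,\qquad
 |\Im L_j|\lesssim|z_l|^2|\eta|\lesssim|\eta|\log^3|z_j|.
\]
This bounds $\Im z_j$. It also shows that either $\epsilon_j\ge\pi/4$ or
$\epsilon_j\ge|\eta|/|\xi|^2\gtrsim\log^{-5}|z_j|$. Finally,
\[
 s_{j-1}/s_j\asymp e^{-\Re\ell}(1+|\Im\ell|/\epsilon_j)
 \lesssim e^{-cs_{l'}}|z_{l'}|^2|\xi|^2\to0 .
\]
The disc in (b) lies in $D_{j-1}$ by induction, and Cauchy's inequality gives
$z_i'=O(|z_i|^2)=o(|z_j|)$ on it for $i\le l$. So $L_j$ varies by $o(1)$. The
disc meets $\R$, so $\Im L_j=o(1)$ on it and it lies in $D_j$. For (c) it
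suffices to show $\Im h_j=O(|\eta|/|z_j|)$. This is clear if
$|\eta|\ge1/|z_j|$, and otherwise follows from (b) and Cauchy's inequality.
\end{proof}

It follows that $\psi_j=z_je^{-1/\xi}$ satisfies $0\le\Re\psi_j\le s_j$ on
$D_j$. Apart from its compact left edge, the boundary of $D_j$ lies in the
bands, and $\Re\psi_j=0$ there.

\paragraph{The classes $\A_j$.}
Fix also real functions $Z_j=z_j+O(|z_j|^{-2})$ on $D_j$, with $Z_1=z_1$. For a
complex Banach space $E$, let $\A_0(E)=E$. Let $\A_j(E)$ consist of the
functions $f:D_j\to E$ with the following properties.
\begin{enumerate}
\item[(A1)] $f$ and $df$ are $O(e^{Cs_j})$.
\item[(A2)] $\db f=O(e^{-c|z_{j+1}|})$ if $j<n$, and $\db f=0$ if $j=n$.
\item[(A3)] For each sign and each $N$ there is a finite sum, with
$\alpha\in\R$ and $f_\alpha\in\A_{j-1}(E)$, such that
\[
 f=\sum_\alpha f_\alpha e^{-\alpha Z_j}+O(e^{-Ns_j})\quad\text{on }B_j^\pm.
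\]
\end{enumerate}
These classes are closed under sums and continuous multilinear operations. We
write $f\triangleright g$ if $f\in\A_j$, $g\in\A_{j-1}$ and
$f-g=O(e^{-\delta s_j})$ on $D_j$. The data $(z_j,Z_j)$ form a \emph{scale} if,
for each $i\ge2$, there is a chain of real functions
$Z_{i,n}\triangleright\dots\triangleright Z_{i,i}=Z_i$ with $Z_{i,j}\in\A_j$.
We put $Z_{1,j}=z_1$. Taylor's formula gives the following rule.
\begin{enumerate}
\item[(T)] Let $f\triangleright g$ with $f\in\A_j$. Suppose that, on the
segments $[g(\xi),f(\xi)]$, each derivative of the smooth map $P$ is at most
$e^{o(s_j)}$ and each derivative of $\db P$ is $O(e^{-c|z_j|})$. If
$\partial^pP(g)\in\A_{j-1}$ for all $p\ge0$, then $P(f)$ satisfies (A1) and
(A3). If it also satisfies (A2), then $P(f)\triangleright P(g)$.
\end{enumerate}
Here and below, derivatives include those of order zero. For example, (T) and
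induction on $j$ give $e^{\alpha Z_{i,j}}\in\A_j$ for real $\alpha$.

We use the maximum principle in the following form. If $f$ is bounded on a
closed set $D\subset D_0$, then
\begin{equation}\label{eq:max}
 \sup_D|f|\le\sup_{\partial D}|f|+C\sup_D|\xi^2\db f|,
\end{equation}
with an absolute constant. Indeed, the Cauchy transform
$\mathcal C(\db f)=(\pi\xi)^{-1}*(1_{\operatorname{int}D}\,\db f)$ is continuous
and bounded by a multiple of the last supremum. The function
$f-\mathcal C(\db f)$ is bounded and holomorphic, and we multiply it by
$\xi^{-t}$ and let $t\downarrow0$.

\begin{lemma}\label{lem:PL}
Let $f:D_j\to\C$ satisfy $f=O(e^{Cs_j})$ and $\db f=O(e^{-c|z_j|})$. If $f$ is
bounded on both bands, it is bounded on $D_j$. If it has limits on both bands,
they are equal, and $f$ has this limit on $D_j$.
\end{lemma}

\begin{proof}
On $\{\xi\in D_j:\epsilon_j\ge|\arg\xi|\}$ we have
$\Re(z_j\xi^{1/2})\gtrsim|\xi|^{1/2}s_j$. Apply \eqref{eq:max} on this set to
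$f\exp(-tz_j\xi^{1/2})$ and let $t\downarrow0$. This proves the first claim.
If the limits are $b^\pm$, apply \eqref{eq:max} to
$(f-b^+)(f-b^-)\xi/(\xi+R)$ on $D_j\cap\{\Re\xi\ge r'\}$, taking first $r'$ and
then $R$ large. It follows that $(f-b^+)(f-b^-)\to0$ on $D_j$. Every large real
point lies on a vertical segment in $D_j$ joining the two bands, so $b^+=b^-$.
\end{proof}

A \emph{monomial} of level $j$ is a function
$\mathfrak m=\exp(-\sum_{i=1}^j\alpha_iz_i)$ with $\alpha_i\in\R$. The ratio of
two distinct monomials tends to $0$ or $\infty$ on $D_j$. Call $f\in\A_j$
\emph{null} if $f=O(e^{-Ns_j})$ on $D_j$ for every $N$.

\begin{proposition}[Dichotomy]\label{prop:dich}
Every $f\in\A_j(\C)$ is null or satisfies $f\sim b\,\mathfrak m$ on $D_j$, with
$b\ne0$ and $\mathfrak m$ a monomial. If $f$ is null and $j<n$, then
$f=O(e^{-Ns_{j+1}})$ on $B_{j+1}^\pm$ for every $N$. If $f$ is null and $j=n$,
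then $f(\xi)=0$ for all large real $\xi$.
\end{proposition}

\begin{proof}
The case $j=0$ is trivial. By induction, null coefficients can be deleted from
(A3), and the others have leading monomials. So on each band either
$f\sim b\,\mathfrak m$ or $f=O(e^{-Ns_j})$ for all $N$. If the first case occurs
on some band, take the largest monomial that occurs and apply
Lemma~\ref{lem:PL} to $f/\mathfrak m$. Otherwise apply it to $fe^{Nz_j}$, and
$f$ is null.

Let $f$ be null and put $\psi=\psi_j$. If $j=n$, then \eqref{eq:max} gives
$|fe^{N\psi}|\le Ce^{CN}$ for all $N$, so $f=0$ where $\Re\psi>C$.

If $j<n$, put $\ell=L_{j+1}-L_j$ and $\ell_t=\ell/(1+t\ell)$ for $t>0$. Since
$\Re\ell>0$ and $\Im\psi\,\Im\ell\ge0$, we have
\[
 \Re(\psi\ell_t)\le\Re\psi/t,\qquad
 |\psi\ell_t|\le|z_j\ell|=o(|z_{j+1}|).
\]
For each $M>0$ the function $fe^{M\psi\ell_t}$ is therefore bounded, and by
\eqref{eq:max} the bound is independent of $t$. Hence $fe^{M\psi\ell}$ is
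bounded. With $c$ as in (A2) and $M\ge e$, set
\[
 \Phi=\tfrac c2M\psi\,(1+\ell-\log M).
\]
The inequality $1+x\le e^x$ gives
$\Re\Phi\le\frac c2|e^\ell|\Re\psi\le\frac c2|z_{j+1}|$. A second use of
\eqref{eq:max} now shows that $|fe^\Phi|\le C$, with $C$ independent of $M$.

At a point of $B_{j+1}^\pm$ choose $\log M=\Re\ell-2$. There
$|\arg\psi|+|\Im\ell|\le\pi/2$, so $\Re\psi\ge\frac2\pi|\psi||\Im\ell|$. Thus
\[
 \Re\Phi=\tfrac c2M(3\Re\psi-\Im\psi\,\Im\ell)
 \gtrsim|z_{j+1}||\Im\ell|\gg|z_{j+1}||\arg\xi|\ge s_{j+1}.\qedhere
\]
\end{proof}

Call a scalar $f\in\A_j$ \emph{resolved} if $f-\sum_{i=2}^jc_iz_i$ is bounded at
the sample points for some $c_i\in\R$.

\begin{lemma}\label{lem:desc}
Let $f\in\A_j(E)$, $j\ge1$.
\begin{enumerate}
\item[\textup{(a)}] If $\|f\|\le e^{o(s_j)}$ at the sample points, then
$f\triangleright g$ for some $g$. For real scalar $f$ one can take $g$ real.
\item[\textup{(b)}] If $f$ is bounded at the sample points, it has a limit $f_0$
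on $D_j$. Moreover $P(f)\in\A_j$ for every Banach-valued map $P$ holomorphic
near $f_0$.
\item[\textup{(c)}] If $f$ is scalar and not null, then $1/f\in\A_j$. If $f$ is
resolved, then $e^f\in\A_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take the two expansions with $N=1$. By the uniform boundedness principle we
may delete each coefficient that is null under every functional
$\omega\in E^*$. No negative exponent remains, for otherwise some $\omega f$
would grow exponentially in $s_j$ on $D_j$, by Proposition~\ref{prop:dich}.
Let $g^\pm$ be the coefficients of exponent zero. If
$\omega(g^--g^+)\sim b\,\mathfrak m$, then $\omega(f-g^+)/\mathfrak m$ has limits
$0$ and $b$ on the two bands, contrary to Lemma~\ref{lem:PL}. So $g^--g^+$ can
also be deleted. For small $\delta$, Lemma~\ref{lem:PL} and uniform boundedness
show that $(f-g^+)e^{\delta z_j}$ is bounded. In the real case, average
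$g^+(\xi)$ and $\overline{g^+(\bar\xi)}$.

(b) Part (a) gives a chain $f\triangleright\dots\triangleright f_0$. Apply (T)
inductively to $P$ and its derivatives.

(c) Apply (b) to $f\exp(\sum\alpha_iZ_{i,j})$ and to $f-\sum c_iZ_{i,j}$,
respectively.
\end{proof}

\paragraph{Extending the scale.}
We call the members of the top class $\A_n(E)$ \emph{tame}. There are two ways
to extend a scale, and both keep tame functions tame.

The first is to substitute $e^\xi$ for $\xi$, and to replace the sample points
by their logarithms. The old $z_j$ becomes the new $z_{j+1}$. The defining
inequalities show that the new $D_{j+1}$ and $B_{j+1}^\pm$ map into the old
$D_j$ and $B_j^\pm$ for $j\ge1$. So the old $\A_j$ lies in the new $\A_{j+1}$.
The old $z_1$ becomes $e^{z_1}$, which is tame and forms a constant chain.

The second inserts a level. Let $f$ be real and tame, with
$z_j\ll f\ll z_{j+1}$ on $\R$ for some $j\ge1$; the upper bound is omitted if
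$j=n$. Lemma~\ref{lem:desc} gives a real chain
$f\triangleright\dots\triangleright f_j$. We claim that, for every real
$g\in\A_j$ with positive leading coefficient and every $N>0$, there is a form
$L$ on $D_j$ such that
\[
 g=e^L(1+O(e^{-Ns_j})).
\]
This is trivial for $j=0$. In general $ge^{\alpha Z_j}\triangleright g_1$ for a
suitable $\alpha$, with $g_1$ of the same kind. Induction provides a form $L'$
on $D_{j-1}$ for which $h=\log(ge^{\alpha z_j-L'})$ is $O(|z_j|^{-2})$. Then
\[
 L=L'-\alpha z_j+h-e^{-Nz_j}\,\mathcal C(e^{Nz_j}\db h)
\]
proves the claim.

Apply the claim to $f_j$ with $N$ large, and insert $z_*=e^L$ and $Z_*=f_j$
above level $j$. The forms $L-L_j$ and $L_{j+1}-L$ are positive, so the old
domains and bands are unchanged. Every $g$ in the old $\A_j$ lies in the new
$\A_j$ and in $\A_*$, with $g\triangleright g$. Hence all old classes and chains
persist, and we again have a scale.

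From now on, an assertion that a function is tame allows finitely many
extensions of the current scale.

\begin{lemma}\label{lem:exp}
A real tame function $f$ can be made resolved, so $e^f$ is tame. If $f>0$ at
the sample points, then $\log f$ is tame.
\end{lemma}

\begin{proof}
If $f$ is unbounded, then $|f|\gg z_1$ by Proposition~\ref{prop:dich}. As long
as $f\sim bz_i$ for some $i$ and $b\ne0$, subtract $bZ_{i,n}$. The index $i$
decreases, so we end with a bounded function or with one that, up to sign, can
be inserted. For the logarithm, make $z_1$ tame and apply
Lemma~\ref{lem:desc}(b) to $f\exp(\sum\alpha_iZ_{i,n})$.
\end{proof}

\subsection{Passages near saddles and saddle-nodes}\label{sec:pass}

\paragraph{Gevrey coefficients.}
A series $\sum g_pw^p$ with coefficients in a Banach space has \emph{level} $l$
if $\|g_p\|\le C^{p+1}\Gamma(1+p/l)$. We recall three standard facts
\cite{Balser}. On a sector of opening less than $\pi/l$ the series has a
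\emph{sum}, that is, a holomorphic function whose $p$th remainders are at most
$C^{p+1}\Gamma(1+p/l)|w|^p$. Two sums differ by $O(e^{-c|w|^{-l}})$.
Differentiation and composition with holomorphic maps take sums to sums on
subsectors.

Let $\G_l$ be the set of smooth germs at $0\in\C$ which, on every narrow sector,
differ from a sum of one fixed series of level $l$ by a function with all
derivatives $O(e^{-c|w|^{-l}})$. A partition of unity in $\arg w$ realizes every
series of level $l$ in $\G_l$.

Fix an integer $k\ge1$ and put $w=t^{-1/k}$, with $t$ large on the Riemann
surface of the logarithm. An \emph{exponent} of degree at most $l$ is a function
$q=q_0\log t+\sum_{i=1}^lq_it^{i/k}$ with $q_i\in\R$. For $0<l<k$, an
\emph{intermediate function} of level $l$ is a smooth function $A$ on a sector
$\frac lk|\arg t|\le\frac\pi2+\delta$ with two properties:
\begin{itemize}
\item all derivatives of $A$ are $O(e^{C|t|^{l/k}})$, and all those of $\db A$
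are $O(e^{-c|t|})$;
\item on narrow sectors about $\frac lk\arg t=\pm\frac\pi2$, it is a finite sum
of terms $e^q(\log t)^pg(w)$ with $\deg q\le l$ and $g\in\G_l$, plus a function
with all derivatives $O(e^{-c|t|^{l/k}})$.
\end{itemize}
Let $\Theta$ consist of the finite sums of products of intermediate functions,
$\log t$, functions $e^q$ with $\deg q<k$, and functions $g(w)$ with $g\in\G_k$.
This class is closed under $\partial_t$.

A \emph{passage function} is a Banach-valued function $P(t)$ such that $P$ and
all its derivatives have the following properties. For each $c>0$, it is bounded
and holomorphic for large $t$ in $\Omega_c=\{\Re t\ge c|t|/\log^5|t|\}$. For
each sign and each $N$, it has a finite expansion
\begin{equation}\label{eq:pf}
 P=\sum_{\alpha\ge0}\theta_\alpha(t)e^{-\alpha t}
   +O\bigl(e^{-N\Re t}+e^{-\delta|t|}\bigr),\qquad\theta_\alpha\in\Theta,
\end{equation}
on the part of $\Omega_c$ in a narrow sector about $\arg t=\pm\pi/2$.

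\begin{lemma}\label{lem:comp}
If $P$ is a passage function and $T\to+\infty$ is real and tame, then $P(T)$ is
tame.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:exp} we may assume that $S=\log T$ and $T^{l/k}$,
$1\le l\le k$, are resolved. Define $J_0<\dots<J_k=J$ by $S\asymp z_{J_0}$ and
$T^{l/k}\asymp z_{J_l}$. Take a real chain
$S=S_n\triangleright\dots\triangleright S_{J_0}$. Put $T_j=e^{S_j}$, with
logarithm $S_j$, and $w_j=e^{-S_j/k}$; for $j<J_0$ put $w_j=0$. Then
$T_j\triangleright T_{j-1}$ for $j>J_0$, and $w_j\triangleright w_{j-1}$ for all
$j$. By Lemma~\ref{lem:desc}(b), a real resolved function differs from a form by
$o(1)$ on $D_j$. Lemma~\ref{lem:geo}(c) therefore gives, on $D_j$ and for
$l\ge1$,
\begin{align}
 &|T_j|^{l/k}\gtrsim|z_{j+1}| &&(J_0\le j<J_l),\label{eq:below}\\
 &\tfrac lk\arg T_j=\Im L_{J_l}+o(1),\quad |T_j|^{l/k}\asymp|z_{J_l}|,\quad
 \Re T_j^{l/k}\asymp s_{J_l}&&(j\ge J_l).\label{eq:above}
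\end{align}

If $\deg q\le l$, then $e^{q(T_j)}\in\A_j$ for $j\ge J_l$, by
Lemma~\ref{lem:desc}(c). If $g\in\G_l$, then (T) and induction give
$g(w_j)\in\A_j$ for $j<J_l$, with (A2) supplied by \eqref{eq:below}. One more use
of (T) shows that $g(w_{J_l})$ satisfies (A3).

Let $A$ be intermediate of level $l$. By \eqref{eq:above}, $T_{J_l}$ maps the
bands of level $J_l$ into the two narrow sectors, so $A(T_{J_l})$ satisfies
(A3). For $j\ge J_l$, all derivatives of $A$ near $T_j$ are $O(e^{Cs_{J_l}})$.
In the narrow sectors this follows from the expansion, and elsewhere from
$s_{J_l}\asymp|z_{J_l}|$. Condition (A2) holds for $J_l\le j<J$ by
\eqref{eq:below} with $l=k$. The derivatives $\partial^pA$ are also
intermediate, so (T) gives $A(T_j)\in\A_j$ for $J_l\le j<J$.

Thus $\theta(T_{J-1})\in\A_{J-1}$ for all $\theta\in\Theta$, and $\theta(T_J)$
satisfies (A3) by (T). By \eqref{eq:above} and Lemma~\ref{lem:geo}(a), $T_j$
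maps $D_j$ into some $\Omega_c$ for $j\ge J$. Now \eqref{eq:pf} shows that
$\partial^pP(T_J)\in\A_J$ for all $p$, and (T) carries this up to level $n$.
\end{proof}

\paragraph{The boundary value problem.}
All our local passages will be reduced to
\begin{equation}\label{eq:bvp}
 \frac{dY}{dt}=\Lambda Y+H(t^{-1/k},Y),\qquad Y^s(t_0)=a,\quad Y^u(T+v)=b,
\end{equation}
a boundary value problem of the kind introduced by Shilnikov \cite{Shil}. Here
$Y\in\C^d$, and $H(w,Y)=O(|w|+|Y|^2)$ is real analytic. The real matrix
$\Lambda$ is triangular and commutes with its diagonal part
$\Lambda_0=\operatorname{diag}(\lambda_i)$, where $\lambda_i\ne0$. The groups
$Y^s$ and $Y^u$ consist of the coordinates with $\lambda_i<0$ and
$\lambda_i>0$; one may be empty. We assume one of the following:
\begin{itemize}
\item $H$ does not depend on $w$, and $k=1$;
\item $d=2$, and either $\lambda_1\ne\lambda_2$ or $\{Y_1=0\}$ is invariant.
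\end{itemize}

\begin{proposition}\label{prop:bvp}
There is $\rho_1>0$ such that the following holds for every large $t_0$.
\begin{enumerate}
\item[\textup{(a)}] For real $T$ and $v$, and $|a|,|b|<\rho_1$, problem
\eqref{eq:bvp} has a unique small solution. Its end values
$(Y^u(t_0),Y^s(T+v))$ extend to a passage function of $T$, with values in the
bounded holomorphic functions of $|a|,|b|<\rho_1$ and $|v|<1$.
\item[\textup{(b)}] Suppose $Y^u$ is scalar, with eigenvalue $\lambda$, and fix
a real $b\ne0$. There are an exponent $q$ of degree less than $k$ and real
holomorphic functions $h,\mu$, with $\mu$ nowhere zero, such that
\begin{equation}\label{eq:lead}
 Y^u(t_0)=h(a)+e^{-\lambda(T+v)-q(T)}\bigl(\mu(a)+o(1)\bigr)
\end{equation}
as $T\to+\infty$, locally uniformly in $(a,v)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work with $|v|<2$. Since $\partial_T=\partial_v$, the conditions on the
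derivatives in (a) then follow from those on the function.

\emph{Step 1: continuation.} Put $\tau=\Re(T+v)$ and $3\gamma=\min|\lambda_i|$.
For $t_0\le\sigma\le\tau$ let
\[
 \kappa=1+\min(\sigma-t_0,\ \tau-\sigma,\ \log^6\sigma),\qquad
 \varpi=\rho e^{-\gamma(\sigma-t_0)}+\rho e^{-\gamma(\tau-\sigma)}
 +\sigma^{-1/(2k)} .
\]
Call a path from $t_0$ to $T+v$ admissible if it is a graph over $\sigma=\Re t$
with slope less than $\kappa$ in absolute value. Such paths form a convex
family, which is nonempty for large $T\in\Omega_c$. Along them, the Green kernel
of $d/dt-\Lambda$ for these boundary conditions, multiplied by $|dt'/d\sigma'|$,
is at most $Ce^{-2\gamma|\sigma-\sigma'|}\kappa(\sigma')^d$.

On $|Y|\le\varpi$ we have $H=O(\varpi^2)$ and $D_YH=O(\varpi)$. Moreover
$\kappa^d\varpi$ is uniformly small when $\rho$ is small and $t_0$ is large. So,
for $|a|,|b|<\rho_1=\rho/C$, the integral equation contracts
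$\{|Y|\le\varpi\}$ into $\{|Y|\le\varpi/2\}$. The linearized problem is uniquely
solvable for the same reason. By the implicit function theorem and uniqueness,
the end values are holomorphic in the data and do not change when the path is
deformed. On a real interval, contraction in the supremum norm gives uniqueness
among all small solutions.

\emph{Step 2: a normal form on $V=\{|\arg t-\pi/2|\le\pi/4\}$.} This step
combines Dulac's truncation with a Gevrey normalization; compare \cite{BD}. Fix
$M\ge2$. Let $\mathcal I$ be the ideal generated by the monomials $m^\beta$ of
degree at least $M$ in each of the groups $m^s,m^u$. A term $m^\beta e_i$ is
\emph{resonant} if $\Delta_{\beta i}=\beta\cdot\lambda-\lambda_i$ vanishes.
Outside $\mathcal I$ there are finitely many resonant terms, and the other terms
have $|\Delta_{\beta i}|\ge c(1+|\beta|)$.

We look for $\phi$ with nonresonant terms and $R$ with resonant terms, all
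outside $\mathcal I$, such that $Y=m+\phi(t,m)$ transforms the equation into
\begin{equation}\label{eq:nf}
 m'=\Lambda_0m+R(t,m)+O(|m^s|^M|m^u|^M).
\end{equation}
With $\tilde H=H+(\Lambda-\Lambda_0)Y$, the condition is
\begin{equation}\label{eq:hom}
 (\partial_t+\Delta)\phi+R=\tilde H(w,m+\phi)-D_m\phi\,R\pmod{\mathcal I}.
\end{equation}
After a diagonal rescaling of $Y$, the function $\tilde H$ is as small as we
wish for $|Y|\le4$ and small $w$. Use the norms
$\sum(1+|\beta|)2^{|\beta|}\|\phi_\beta\|$ and $\sum2^{|\beta|}\|R_\beta\|$, with
coefficients in the Banach algebra of formal series normed by
\begin{equation}\label{eq:gnorm}
 \Bigl\|\sum g_pw^p\Bigr\|=\sum|g_p|\varepsilon^p/\Gamma(1+p/k).
\end{equation}
In this algebra $\partial_t=-k^{-1}w^{k+1}\partial_w$ has norm at most
$\varepsilon^k$. For small $\varepsilon$, contraction therefore solves
\eqref{eq:hom} by real series of level $k$.

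Sums of these series satisfy \eqref{eq:hom} on $V$ up to $O(e^{-c|t|})$. We
remove this error by a second contraction. Drop the factors $2^{|\beta|}$, and
give the coefficients of the correction the norm
$\sup e^{c\Im t/2}|\cdot|$ on the part of $V$ where $\Im t$ is large. The
operator $\partial_t+\Delta_{\beta i}$ has a right inverse of norm at most
$\sqrt2/|\Delta_{\beta i}|$, obtained by integrating along the ray of direction
$e^{3\pi\mathrm i/4}$ or $e^{\pi\mathrm i/4}$ according to the sign of
$\Delta_{\beta i}$. This gives exact solutions $\phi,R$ that are sums of the same
series. They satisfy
\[
 \phi=O(|w|+|m|^2),\qquad R=(\Lambda-\Lambda_0)m+O(|w||m|+|m|^2).
\]
In the autonomous case they are independent of $t$. The construction preserves
an invariant plane $\{Y_1=0\}$, so in all cases the linear part of $R$ is
triangular.

\emph{Step 3: the middle of the path.} Let $T\in\Omega_c$ with
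$\arg T\ge5\pi/12$. Fix a large $t_1$ with $\arg t_1=\pi/3$ and a large $L>0$,
and put $T'=T-L$. Choose an admissible path that begins with an admissible path
to $t_1$, continues in $V$ to $T'$, and ends with the segment $[T',T+v]$. On the
middle piece $\kappa^d\varpi$ is as small as we wish, so \eqref{eq:nf} applies.
Both $m^s=0$ and $m^u=0$ are invariant for \eqref{eq:nf}. The kernel bound and
Gronwall's inequality give
\begin{equation}\label{eq:decay}
 |m^s|\le Ce^{-\gamma\sigma},\qquad|m^u|\le Ce^{-\gamma(\tau-\sigma)} .
\end{equation}
Let $W_i$ be the finite vector of monomials $m^\beta\notin\mathcal I$ with
$\beta\cdot\lambda=\lambda_i$; one of them is $m_i$. By \eqref{eq:nf} and
\eqref{eq:decay},
\begin{equation}\label{eq:lin}
 W_i'=(\lambda_i+B(t))W_i+O(e^{-\gamma M\tau}).
\end{equation}
If the monomials are ordered by degree and then lexicographically, $B$ is
triangular. Its entries are sums of level $k$, and its diagonal vanishes at
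$w=0$.

Let $\Psi'=B\Psi$ be a fundamental matrix. The entries of $\Psi^{\pm1}$ are at
most $e^{o(\tau)}$ on the path. We claim that they agree with members of
$\Theta$, up to $O(e^{-c|t|})$, near $\arg t=\pi/2$. In the autonomous case they
are polynomials. Otherwise write
\[
 \exp\int\partial_{m_i}R_i(t,0)\,dt=e^{q_i}g_i(w),
\]
where $q_i$ is an exponent of degree less than $k$ and $g_i$ is a sum with
$g_i(0)=1$. Since $d=2$, the integer vectors orthogonal to $\lambda$ are
multiples of one vector. So there is a single exponent $Q$ such that the entries
of $\Psi^{\pm1}$ are polynomials in the $(e^{q_i}g_i)^{\pm1}$ and in iterated
integrals of functions $e^{pQ}g(w)$, with $p\in\mathbb Z$ and $g$ a sum of level
$k$. If $\deg Q=0$, termwise integration proves the claim.

Let $l=\deg Q>0$. A formal term $e^{pQ}w^{-i}(\log t)^jg(w)$, with $g$ of level
$l$, has a primitive that is a finite sum of such terms. For $p=0$ integrate
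termwise. For $p\ne0$ invert $1+(pQ')^{-1}\partial_t$ and use induction on $j$.
The inversion is possible because $(Q')^{-1}\partial_t$ is an analytic multiple
of $w^{l+1}\partial_w$, which is small in the norm \eqref{eq:gnorm} with $l$ in
place of $k$.

Now replace each $g$ in an iterated integral by its realization in $\G_k$, and
integrate along the real axis to $|t|$ and then along the circle to $t$. If the
integrand $A$ is intermediate of level $l$, Stokes' formula shows that the
integral has differential $A\,dt+O(e^{-c|t|})$, with all derivatives. On each of
the two narrow sectors, it therefore differs from a realization of the formal
primitive by a constant plus $O(e^{-c|t|^{l/k}})$. So it is again intermediate.
Near $\arg t=\pi/2$ it differs from the holomorphic primitive by a constant plus
$O(e^{-c|t|})$. The claim follows by induction on the number of integrations.
The same argument applies to $\Psi(t-L)$.

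\emph{Step 4: matching.} Put $y=(m^u(t_1),m^s(T'))$, which is
$O(e^{-\gamma\tau})$. By Step~1 on the first piece, $Y^u(t_0)$ and $Y^s(t_1)$
are holomorphic functions of $a$ and $Y^u(t_1)$. Likewise, on the last segment,
$Y^u(T')$ and $Y^s(T+v)$ are holomorphic functions of $w=T^{-1/k}$, $b$, $v$ and
$Y^s(T')$. These functions are bounded independently of $t_1$ and $L$. When
$Y^u(t_1)=0$, the second term of $\varpi$ can be dropped, so $Y^s(t_1)\to0$ as
$t_1\to\infty$; the analogous statement holds on the last segment as
$L\to\infty$.

Since $m\mapsto Y$ is $C^1$-close to the identity near $0$, the implicit
function theorem expresses $m(t_1)$, $m(T')$ and both end values as holomorphic
functions of $(a,b,v,y)$, for small $y$. As functions of $w$ these are sums of
level $k$. Integrate \eqref{eq:lin} from $t_1$ to $T'$ if $\lambda_i<0$, and
from $T'$ to $t_1$ if $\lambda_i>0$. Near $\arg T=\pi/2$ this gives a finite sum
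\[
 y=\sum_{i,j}e^{-|\lambda_i|T}\theta_{ij}(T)\,g_{ij}(w;a,b,v,y)
   +O\bigl(e^{-(\gamma M-1)\tau}+e^{-c|T|}\bigr),
\]
with $\theta_{ij}\in\Theta$, and with $g_{ij}\in\G_k$ holomorphic in the other
variables. Substitute this equation into itself finitely many times, expanding
in powers of $y$. Since $M$ is arbitrary, we obtain \eqref{eq:pf} for $y$ and
then for the end values. The lower sector is symmetric. This proves (a).

\emph{Step 5: the leading term.} If $m^u$ is scalar, every nonlinear term of its
equation in \eqref{eq:nf} is $O(|m^s||m^u|^2)$. By \eqref{eq:decay},
\[
 m^u(t_1)=\text{const}\cdot e^{-\lambda T-q(T)}m^u(T')(1+o(1)),
\]
where $q$ is the corresponding $q_i$. As $T\to\infty$, the last segment tends to
a nonzero solution in the unstable manifold of the equation with $w=0$, on which
$m^u$ is a linearizing coordinate. So $m^u(T')$ tends to a nonzero multiple of
$e^{-\lambda v}$. For fixed $a$, the map $m^u(t_1)\mapsto Y^u(t_0)$ is
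holomorphic and injective, so its derivative does not vanish.

This proves \eqref{eq:lead} on the rays $\arg T=\pm5\pi/12$, with conjugate
functions $h^\pm,\mu^\pm$. The rays bound a sector of opening less than $\pi$.
Apply the classical Phragm\'en--Lindel\"of and Lindel\"of theorems there, first
to $Y^u(t_0)$ and then to $e^{\lambda T+q(T)}(Y^u(t_0)-h^+)$. They give
$h^+=h^-$, $\mu^+=\mu^-$, and \eqref{eq:lead} on the real axis.
\end{proof}

\subsection{The return map and the proof of Theorem~\ref{thm:main}}
\label{sec:return}

Suppose that $K$ contains distinct limit cycles $\gamma_\nu$. We pass to
subsequences freely. Let $\Gamma$ be their Hausdorff limit, a compact invariant
set. The minimal periods tend to infinity. Otherwise, near a limit of the pairs
(point, period), the semianalytic set
$\{(x,t):\varphi_t(x)=x,\ F(x)\ne0,\ t>0\}$ would have infinitely many
components in a small ball, which is impossible \cite{BM}.

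\paragraph{Consequences of monotonicity.}
Call a vector \emph{signed} if its entries are all positive or all negative. By
Hirsch's nonordering theorem \cite{H82,Smith}, no difference of two points of a
periodic orbit is signed. Hence $F$ is not signed on $\gamma_\nu$ or on
$\Gamma$.

In case (K) the $\gamma_\nu$ lie in the open orthant, since planar competitive
systems have no periodic orbits. Also $G_i(0)>0$, as otherwise $x_i$ would
always decrease, and so $0\notin\Gamma$. Let $I(x)=\{i:x_i>0\}$ in case (K), and
$I(x)=\{1,2,3\}$ in case (I). Then
\begin{equation}\label{eq:unsigned}
 (F_i(x))_{i\in I(x)}\ \text{is not signed for }x\in\Gamma .
\end{equation}
In case (K) this holds because $v=G(\varphi_{-t}x)$ satisfies
\begin{equation}\label{eq:back}
 \dot v_i=\sum_j|\partial_jG_i|\,x_jv_j .
\end{equation}
If $v$ were signed on $I(x)$, it would grow exponentially, although $G$ is
bounded on $\Gamma$.

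Next, \emph{each regular point $p\in\Gamma$ has a flow box that $\gamma_\nu$
crosses at most once.} Let $\pi$ be the projection along $\one=(1,1,1)$.
Nonordering gives $|x-x'|\le C|\pi(x-x')|$ on $\gamma_\nu$. So $\pi\gamma_\nu$
is a Jordan curve, and near $\pi p$ its velocity is close to $\pi F(p)\ne0$. All
its crossings of a short transversal have the same direction, so there is at
most one.

At an equilibrium $e\in\Gamma$, the block of $DF(e)$ indexed by $I(e)$ has a
simple real eigenvalue $\lambda_*$ with a positive eigenvector, and the other
eigenvalues of the block have larger real part (Perron--Frobenius). In case (K)
we have $\lambda_*<0$, and the eigenvalues outside the block are the real
numbers $G_i(e)$, $i\notin I(e)$.

There is no pair $\pm\mathrm i\omega\ne0$ of eigenvalues at $e$. Otherwise
magnify $\gamma_\nu$ about $e$ by the inverse of its distance from $e$. In the
limit we get a nonzero orbit of the linearized system whose velocity is never
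signed. It has no $\lambda_*$-component, since that would dominate in backward
time. So it is an ellipse, and the flow box argument applied to it shows that
the periods are bounded.

The center manifold at $e$ thus has dimension at most one. By the reduction
theorem \cite[Chapter~5]{Kuz}, the local flow is topologically equivalent to the
product of the center flow and a linear hyperbolic flow. By analyticity, $e$ is
isolated or the center flow is trivial. In both cases, an orbit starting near
$e$ converges to an equilibrium or reaches a fixed compact set of regular
points. It follows that $\Gamma$ contains regular points. The $\omega$-limit set
of such a point has no regular point, because a second visit to a flow box would
bound the periods. So its forward orbit converges to an equilibrium $e$.

By \eqref{eq:unsigned}, this orbit does not lie in a one-dimensional stable or
center manifold belonging to $\lambda_*$. Also, $e$ does not have a neighborhood
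in which all orbits converge. These two facts force $\lambda_*<0$ and $e$ to be
isolated, with real eigenvalues whose signs are
\[
 (-,-,+),\qquad(-,-,0),\qquad\text{or}\qquad(-,0,+).
\]
In the last case the orbit arrives along the center direction.

\paragraph{Reduction of the three passages to \eqref{eq:bvp}.}
For $(-,-,+)$, use the original time and a linear change of coordinates. In the
other cases, let $k+1$ be the order of the field on the center manifold.

For $(-,-,0)$, choose analytic coordinates $(w,Y)$ in which the stable manifold
is $w=0$. Suppose $\dot w=w^pg(Y)+O(w^{p+1})$ with $1\le p\le k$. Then $g(0)=0$,
so $\chi=\int_0^\infty g\circ\varphi_s\,ds$ is analytic on the stable manifold.
Replace $w$ by $we^\chi$ if $p=1$, and by $w+w^p\chi$ if $p>1$. This raises $p$,
and after finitely many steps $\dot w$ is $w^{k+1}$ times a unit.

On a side where $|w|$ decreases, all nearby orbits converge. So the $\gamma_\nu$
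pass on a side, say $w>0$, where $w$ increases, and the incoming limit orbit
lies in $w=0$. The variable $t=w^{-k}$ gives \eqref{eq:bvp} with $Y=Y^u$. The
orbit enters at $t=T$ and exits at $t=t_0$. The two eigenvalues can coincide
only in case (K), when $\lambda_*=G_i(e)$ for some $i\notin I(e)$. We then take
$Y_1=x_i$, so that $\{Y_1=0\}$ is invariant.

For $(-,0,+)$, choose coordinates $(w,y,z)$ with diagonal linear part, in which
the unstable manifold is the $y$-axis and the center coordinate $w$ is positive
on the incoming orbit. Substitute $z=wz'$. The new field is analytic and leaves
$w=0$ invariant. It has exactly one equilibrium on the line $w=y=0$, with the
same eigenvalues as before. Its unstable manifold is a graph $z'=\zeta(y)$ in
$w=0$, and we take $z'-\zeta(y)$ as the new $z$. Do this $k+1$ times.

The incoming orbit is asymptotic to the formal center manifold to all orders in
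$w$. So each of its lifts has a limit, which must be the new equilibrium. Now
$\dot w$ and $\dot y$ depend on $z$ only through terms $O(w^{k+1})$. The changes
of $w$ used above, with $\chi(y)=-\int_{-\infty}^0g\circ\varphi_s\,ds$ on the
unstable manifold, again make $\dot w$ equal to $w^{k+1}$ times a unit. With
$t=w^{-k}$ we obtain \eqref{eq:bvp} for $(Y^s,Y^u)=(z,y)$. Here, as for
$(-,-,+)$, the orbit enters at $t=t_0$ and exits transversally when $Y^u$
reaches a fixed small value $b\ne0$. In all three cases the duration of the
passage is comparable to $T$.

Now follow $\gamma_\nu$ through successive passages. There are finitely many
isolated equilibria in $K$, so the limits of the exit points lie in a compact
set of regular points. After finitely many passages two exits lie in the same
flow box, and $\gamma_\nu$ has closed up. We obtain points $p_\nu\in\gamma_\nu$
tending to a regular point $p$, and periods $\T_\nu\to\infty$, such that the
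orbit of $p_\nu$ over $[0,\T_\nu]$ consists of a fixed finite list of passages
joined by arcs of bounded duration.

Put $\varsigma_u(x)=x+u\one$ in case (I) and $\varsigma_u(x)=e^ux$ in case (K).
By \eqref{eq:unsigned}, there is a plane $\Sigma$ through $p$ that is transverse
to $F(p)$ and invariant under $\varsigma_u$. We may assume $p_\nu\in\Sigma$. Let
$\Pi$ be the map to $\Sigma$ obtained by following this list of arcs and
passages, so that $\Pi p_\nu=p_\nu$.

\begin{lemma}\label{lem:return}
There is a constant $C_1$ with the following property. Let $X(\xi,u)$ be tame,
with values in the bounded holomorphic $\C^3$-valued functions of $|u|<1$, and
real for real $\xi,u$. Suppose that $x_\nu=X(\xi_\nu,0)$ satisfies
\[
 \sup_{0\le t\le\T_\nu}|\varphi_t(x_\nu)-\varphi_t(p_\nu)|\to0,\qquad
 \sup_u|X(\xi_\nu,u)-x_\nu|\le e^{-C_1\T_\nu}.
\]
Then $\Pi X$ is defined for all large real $\xi$ and real $u$, and extends to a
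tame function of the same kind. There is also a real tame $\T$ with
$C_1^{-1}\le\T(\xi_\nu)/\T_\nu\le C_1$.
\end{lemma}

\begin{proof}
The orbit of $x_\nu$ makes the same passages as that of $p_\nu$, with lengths
$T_\nu\lesssim\T_\nu$. By Gronwall's inequality, the variation in $u$ of each
entry point is at most $e^{-(C_1-C_0)\T_\nu}$, where $C_0$ depends only on $F$
and $K$. Arcs of bounded duration and changes of chart preserve tameness, by
Lemma~\ref{lem:desc}(b). That lemma also covers substitution into a holomorphic
function and the solution of a nondegenerate implicit equation, since both are
holomorphic operations on Banach spaces of holomorphic functions.

At a point of type $(-,-,0)$, let $(w(u),b(u))$ be the entry point. Put
$T=w(0)^{-k}$ and $v(u)=w(u)^{-k}-T$. These are tame, and $v\to0$ if $C_1$ is
large. The exit point is tame by Proposition~\ref{prop:bvp}(a) and
Lemma~\ref{lem:comp}.

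At the other points, let $(a(u),y(u))$ be the entry values of $(Y^s,Y^u)$, and
let $P(T,a)$ denote the value $Y^u(t_0)$ given by \eqref{eq:bvp} with $v=0$. Put
\[
 y_*=y(0)-h(a(0)),\qquad S=-\log\bigl(y_*/\mu(a(0))\bigr).
\]
By \eqref{eq:lead} and Lemma~\ref{lem:exp}, $S$ is real and tame, and
$S(\xi_\nu)=\lambda T_\nu+q(T_\nu)+o(1)$. The map $T\mapsto(S-q(T))/\lambda$ has
derivative $O(T^{-1/k})$. Iterating it $k$ times from $S/\lambda$ gives a tame
$T$ with $T(\xi_\nu)-T_\nu\to0$. By Lemma~\ref{lem:comp}, the function
\[
 (u,v)\longmapsto\frac{P(T+v,a(u))-y(u)}{y_*},\qquad|v|<\tfrac12,
\]
is tame. If $C_1$ is large, \eqref{eq:lead} shows that it tends to
$e^{-\lambda v}-1$ at the sample points. Its zero $v(u)$ near $0$ is therefore
tame, and so is the exit point. For real $\xi$ and $u$, the solution of
\eqref{eq:bvp} is a real orbit from the entry point to the exit point. Finally,
let $\T$ be the sum of the functions $T$ over the passages.
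\end{proof}

\paragraph{A tame curve that nearly meets the cycles.}
Use the coordinates $x$ in case (I) and $\log x$ in case (K), so that
$\varsigma_u$ is translation by $u\one$. Take a backward orbit that stays within
a small fixed distance of the backward orbit of $p_\nu$. Let $v$ solve its
variational equation, with $v(0)=\one$. Then, uniformly for large $\nu$,
\begin{equation}\label{eq:expand}
 v_i(t)\ge c|v(t)|,\qquad|v(t)|\ge ce^{c(t-s)}|v(s)|\quad(t\ge s\ge0).
\end{equation}
In case (K) the equation is \eqref{eq:back}, whose three right-hand sides are
comparable; both claims follow because $0\notin\Gamma$. In case (I) the first
claim holds because the backward time-one derivatives are uniformly positive
matrices \cite{Smith}. Near each equilibrium passed, the pairing of $v$ with the
positive left eigenvector for $\lambda_*$ grows at rate at least
$|\lambda_*|/2$. The rest of a turn consists of boundedly many intervals of
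bounded length, and $\T_\nu\to\infty$. This gives the second claim.

Fix an integer $M$, to be chosen below, and consider the curve
$u\mapsto\varphi_{-M\T_\nu}(\varsigma_up_\nu)$ through $p_\nu$. By
\eqref{eq:expand}, an arc of this curve of length $l$ has image of length at
most $Cle^{-ct}$ under $\varphi_t$, for $0\le t\le M\T_\nu$. The curve can
therefore be continued to a fixed length on both sides of $p_\nu$, with
\eqref{eq:expand} valid throughout.

By \eqref{eq:unsigned}, there is a covector $\omega\ge0$, nonzero on $I(p)$,
with $\omega F(p)=0$. By \eqref{eq:expand}, it is uniformly positive on the
tangents of these curves near $p$. Let $F(p)$ and $\mathbf e$ span
$\ker\omega$. The curves then cross the local surface
$\{\varphi_\theta(p+s\mathbf e)\}$ at points with parameters
$\theta_\nu,s_\nu\to0$ and
\[
 |u_\nu|\le e^{-cM\T_\nu}.
\]
The orbit of $p+s_\nu\mathbf e$ stays within $o(1)$ of that of $p_\nu$ for $M$
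turns. Since the orbit of $p$ converges, $s_\nu\ne0$, and we may assume
$s_\nu>0$.

Start with the scale consisting of $z_1=e^\xi$ alone, and define the sample
points by $e^{-z_1(\xi_\nu)}=s_\nu$. Apply Lemma~\ref{lem:return} $M$ times to
the tame curve $p+e^{-z_1}\mathbf e$. This gives a tame curve $X_0$ in $\Sigma$
with
\[
 X_0(\xi_\nu)=\varsigma_{u_\nu}p_\nu .
\]

\paragraph{Correction to a curve of periodic points.}
Let $\Delta_\nu(u)=\Pi(\varsigma_up_\nu)-\varsigma_up_\nu$, so that
$\Delta_\nu(0)=0$. Increasing $C_1$ if necessary, $\Delta_\nu$ is holomorphic
and uniformly bounded on $|u|\le e^{-C_1\T_\nu}$. We claim that
\begin{equation}\label{eq:nondeg}
 |\Delta_\nu'(0)|\ge e^{-C_1\T_\nu}.
\end{equation}
Let $n_\nu=\partial_u\varsigma_up_\nu|_{u=0}$, and choose $\omega_\nu\to\omega$
with $\omega_\nu F(p_\nu)=0$. Modulo $F(p_\nu)$, we have
$\Delta_\nu'(0)=D\varphi_{\T_\nu}n_\nu-n_\nu$. So, by \eqref{eq:expand},
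\[
 \omega_\nu D\varphi_{-\T_\nu}\Delta_\nu'(0)
 =\omega_\nu n_\nu-\omega_\nu D\varphi_{-\T_\nu}n_\nu\to-\infty .
\]
Since $\|D\varphi_{-\T_\nu}\|\le e^{C_0\T_\nu}$, this proves \eqref{eq:nondeg}.

Put $\varepsilon=e^{-4C_1^2\T}$, which is tame. At the sample points it lies
between $e^{-4C_1^3\T_\nu}$ and $e^{-4C_1\T_\nu}$. The constants $c$ and $C_1$
do not depend on $M$, so we may take $M>4C_1^3/c$. Then
$u_\nu=o(\varepsilon(\xi_\nu))$. Lemma~\ref{lem:return} applies to
$X=\varsigma_{\varepsilon u}X_0$ and shows that
\[
 \mathcal D(\xi,u)=\Pi X-X
\]
is tame. At the sample points it equals $\Delta_\nu(u_\nu+\varepsilon u)$.

Choose a coordinate $i$ in which $\Delta_\nu'(0)$ is largest along a
subsequence. Cauchy's inequality gives $\Delta_\nu''=O(e^{2C_1\T_\nu})$ on
$|u|\le2\varepsilon$. Together with \eqref{eq:nondeg}, this shows that
\[
 \mathcal D_i(\xi_\nu,u)\big/\partial_u\mathcal D_i(\xi_\nu,0)\to u
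\]
uniformly on the unit disc. By Lemma~\ref{lem:desc}, the zero $u_*(\xi)$ of
$\mathcal D_i$ near $0$ is real and tame. By uniqueness,
$u_*(\xi_\nu)=-u_\nu/\varepsilon(\xi_\nu)$.

The tame function $\mathcal D(\xi,u_*(\xi))$ thus vanishes at all sample points.
By Proposition~\ref{prop:dich}, it vanishes for all large real $\xi$. So
$X(\xi,u_*(\xi))$ is a continuous curve of periodic points, with continuously
varying period, that passes through all but finitely many $p_\nu$. Since
$\gamma_\nu$ is isolated, the set of $\xi$ for which the curve lies on
$\gamma_\nu$ is both open and closed. Hence the $\gamma_\nu$ eventually coincide.
This contradiction proves Theorem~\ref{thm:main}.\qed

\section{Consequences for limit-cycle problems}

\paragraph{1. Models of three competing species.}
We prove Corollary~\ref{cor:kol}. Let $k_i$ be the zero of $G_i$ on the
$x_i$-axis. At a maximum of $x_i$ along a periodic orbit we have $G_i=0$, and so
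$x_i\le k_i$. Thus all periodic orbits lie in $\prod[0,k_i]$. The matrix $DF$ is
invertible at the origin and at each positive equilibrium. At any other
equilibrium $e$, some $G_i(e)$ with $e_i=0$ is nonzero. This number and
$\lambda_*<0$ are two nonzero eigenvalues, counted with multiplicity. All
equilibria are therefore elementary, and Theorem~\ref{thm:main} applies.\qed

The hypotheses hold whenever $G_i=g_i((Ax)_i)$, where $A$ is a positive
invertible matrix, the $g_i$ are analytic with $g_i'<0$, and a positive
equilibrium exists. This includes the nine-cycle systems of \cite{WSD,LTY}.

\paragraph{2. The planar theorem.}
Let $F_0$ be an analytic vector field on the plane $\one^\perp$, and let $\pi$
be the orthogonal projection onto that plane. As in Smale's construction
\cite{Smale}, the field $F_0(\pi x)-\lambda(\one\cdot x)\one$ is of type (I) on
any given ball when $\lambda$ is large. It has the same periodic orbits as
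$F_0$. Its equilibria are elementary exactly when those of $F_0$ have a nonzero
eigenvalue. Theorem~\ref{thm:main} therefore contains non-accumulation on
elementary polycycles in the plane. The same construction with a smooth $F_0$
shows that analyticity cannot be weakened to $C^\infty$.

\paragraph{3. What is not proved.}
We have not removed the hypothesis on double zero eigenvalues. After blowing up
such a point, the third direction becomes infinitely fast, and the resulting
passages are not covered by Proposition~\ref{prop:bvp}. The argument also treats
one system at a time and gives no numerical bound. In particular, it does not
decide whether the number of limit cycles is bounded over all three-species
competitive Lotka--Volterra systems, that is, whether the number
$H_{\mathrm{LV3}}$ of \cite{WSD} is finite.

\end{document}
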